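\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Cent}{\operatorname{Cent}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}

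\begin{document}

\begin{center}
{\LARGE\bf Rigidity and classification of the\\[0.5ex] Baumslag-Solitar group C$^*$-algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $G$ be a group with trivial amenable radical that acts on a locally finite tree with stabilizers virtually $\Z^d$. We show that $C^*_r(G)$ remembers the image of the modular homomorphism $G\to\GL_d(\Q)$: every group with the same reduced C$^*$-algebra commensurates a copy of $\Z^d$ and has the same modular image, up to conjugacy. As a consequence, the C$^*$-simple Baumslag-Solitar groups are completely classified by their reduced C$^*$-algebras. We also find infinitely many finitely presented groups whose reduced C$^*$-algebras are simple, have the same K-theory, generate the same II$_1$ factor, and are pairwise nonisomorphic. The invariant behind these results is a pseudogroup of affine transformations of the $d$-torus.
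\end{abstract}

\section{Introduction and statement of the main results}

A basic question about a countable group $G$ is how much of it survives in the reduced C$^*$-algebra $C^*_r(G)$. Torsion-free abelian groups can be fully recovered (\cite{Sc74}), and so can finitely generated torsion-free $2$-step nilpotent groups (\cite{ER18}). These results exploit the center and the ideals of the algebra. At the other extreme lie the C$^*$-simple groups, for which $C^*_r(G)$ is simple and has a unique trace. Here, two tools have been available. The first is K-theory, which distinguishes the algebras $C^*_r(\F_n)$ (\cite{PV82}). The second is the II$_1$ factor $L(G)$, which is determined by $C^*_r(G)$ because the trace is unique. It allows one to transfer rigidity theorems from Popa's deformation/rigidity theory, as in \cite{CI17}.

Recent work has revealed much flexibility. The free group factors are all isomorphic (\cite{OA26}), and there are now isomorphism theorems for reduced free product C$^*$-algebras (\cite{HP26,ELN26,CHS26}). So one may wonder whether a simple reduced group C$^*$-algebra carries any information beyond its K-theory and its II$_1$ factor. We show that it does, for the Baumslag-Solitar groups
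$$\BS(n,m)=\langle a,b\mid ba^nb^{-1}=a^m\rangle$$
and their generalizations of arbitrary rank.

By \cite[Theorem 4.9]{Iv07}, the algebra $C^*_r(\BS(n,m))$ is simple if and only if it has a unique trace, if and only if $|n|,|m|\geq 2$ and $|n|\neq|m|$. We may then normalize so that $2\leq n<|m|$, and distinct such pairs give nonisomorphic groups (\cite{Mo91}). All these groups are measure equivalent (\cite{GPTTW26}). On the other hand, Meesschaert and Vaes proved in \cite{MV13} that $L(\BS(n,m))$ remembers $n/|m|$. They associated a measured equivalence relation to the abelian subalgebra generated by $a$, and showed that it is hyperfinite of type III$_{n/|m|}$.

The number $m/n$ generates the image of the modular homomorphism. Recall that a subgroup $\Sigma<G$ is \emph{commensurated} if $\Sigma\cap g\Sigma g^{-1}$ has finite index in $\Sigma$ for all $g\in G$. When $\Sigma$ is virtually $\Z^d$, conjugation defines the \emph{modular homomorphism} $\Delta_G:G\to\GL_d(\Q)$. Our main result recovers $d$ and $\Delta_G(G)$ from $C^*_r(G)$, with no assumption on the group to which $G$ is compared.

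\begin{mainthm}\label{thm.A}
Let $G$ be a countable group with trivial amenable radical, acting on a locally finite tree with vertex stabilizers virtually $\Z^d$, $d\geq 1$. Let $\Gamma$ be any countable group with $C^*_r(\Gamma)\cong C^*_r(G)$. Then $\Gamma$ has a commensurated subgroup isomorphic with $\Z^d$, and the corresponding groups $\Delta_\Gamma(\Gamma)$ and $\Delta_G(G)$ are conjugate in $\GL_d(\Q)$.

If $\Gamma$ also acts on a locally finite tree with vertex stabilizers virtually $\Z^{d'}$, $d'\geq1$, then these stabilizers are commensurate with that subgroup. In particular, $d'=d$.
\end{mainthm}

Theorem \ref{thm.A} covers all C$^*$-simple generalized Baumslag-Solitar groups, that is, all C$^*$-simple fundamental groups of finite graphs of groups with vertex and edge groups $\Z^d$. Every finitely generated subgroup of $\GL_d(\Q)$ that contains the scalar $2$ occurs as $\Delta_G(G)$. For $d=1$, the invariant is the subgroup $\Delta_G(G)$ of $\Q^\times$ itself. Neither the rank $d$ nor the signs in $\Delta_G(G)$ can be read off from $L(G)$; see Remark \ref{rem.final}.

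Combining \cite{MV13} with K-theory determines $\BS(n,m)$ up to at most two possibilities. It does not separate, for instance, $\BS(10,15)$ from $\BS(2,-3)$. Theorem \ref{thm.A} completes the classification.

\begin{mainthm}\label{thm.B}
Let $2\leq n<|m|$ and let $n',m'$ be nonzero integers. Then $C^*_r(\BS(n,m))\cong C^*_r(\BS(n',m'))$ if and only if $\BS(n,m)\cong\BS(n',m')$.
\end{mainthm}

Our last result shows that the new invariant is independent of the two classical ones.

\begin{mainthm}\label{thm.C}
There are infinitely many finitely presented, torsion-free, C$^*$-simple groups $G_k$ with the following properties.
\begin{enumerate}
\item The II$_1$ factors $L(G_k)$ are all isomorphic.
\item The algebras $C^*_r(G_k)$ all have the same K-theory, including the class of the unit and the pairing with the trace.
\item The algebras $C^*_r(G_k)$ are pairwise nonisomorphic.
\end{enumerate}
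\end{mainthm}

We do not prove that the groups in Theorem \ref{thm.A} are C$^*$-superrigid, nor that our invariants are complete for all generalized Baumslag-Solitar groups. We also do not address the converse of the von Neumann algebraic theorem of \cite{MV13}.

Our approach is a topological counterpart of \cite{MV13}. A commensurated subgroup $\Sigma\cong\Z^d$ gives rise to a pseudogroup of affine transformations of the torus $\widehat\Sigma$, whose orbits play the role of the equivalence relation in \cite{MV13}. The key step is Theorem \ref{thm.pseudo}. It says that if two such subgroups in one C$^*$-algebra dominate each other \emph{in operator norm}, then their pseudogroups are locally conjugate by a homeomorphism. Such a homeomorphism is automatically smooth, and its derivative conjugates the modular images.

To prove Theorem \ref{thm.A}, we must first locate a commensurated subgroup in the unknown group $\Gamma$. This is done in Section \ref{sec.A}, by adapting three known techniques to the operator norm. They are Ozawa's use of the Akemann-Ostrand property (\cite{Oz03}, \cite[Chapter 15]{BO08}), the comultiplication of \cite{PV09,IPV10}, and Ioana's ultrapower method for producing subgroups with large centralizers (\cite{Io11}, see also \cite{DHI16}). As in \cite{ER18}, we recognize $\Z^d$ by showing that its dual is locally Euclidean.

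\section{Preliminaries}

All groups are countable. We write $\Cent_G(E)$ for the centralizer of a subset $E\subset G$.

\subsection{Commensurated subgroups}\label{subsec.comm}

Let $\Sigma<G$ be commensurated. A subset of $G$ is \emph{$\Sigma$-bounded} if it is contained in finitely many left cosets of $\Sigma$, or equivalently in finitely many right cosets. This notion depends only on the commensurability class of $\Sigma$.

When $\Sigma=\Z^d$, we let $\Delta_G(g)\in\GL_d(\Q)$ be the matrix that agrees with $\sigma\mapsto g\sigma g^{-1}$ on $\Sigma\cap g^{-1}\Sigma g$. Up to conjugacy, $\Delta_G$ also depends only on the commensurability class.

Assume moreover that $d\geq 1$ and that $G$ has trivial amenable radical. Then the intersection of all conjugates of $\Sigma$ is trivial. Also, the normal subgroup $\ker\Delta_G$ contains $\Sigma$ and is therefore nonamenable. Every finitely generated subgroup of $\ker\Delta_G$ centralizes a finite index subgroup of $\Sigma$. So, \emph{some finite index subgroup of $\Sigma$ has a nonamenable centralizer}.

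\subsection{The two-sided regular representation}\label{subsec.two}

Put $B=C^*_r(G)$ and $M=L(G)$, with canonical unitaries $u_g$ and trace $\tau$. We view $M$ inside $\cH=L^2(B,\tau)=\ell^2(G)$. For $F\subset G$, we denote by $P_F$ the projection onto $\ell^2(F)$.

The algebraic tensor product $B\odot B\op$ acts on $\cH$ by left and right multiplication. For $z\in B\odot B\op$, we write $\|z\|$ for the norm of this action and $\|z\|_{\min}$ for the minimal tensor norm. We let
$$\cC\subset\operatorname{B}(\cH)$$
be the C$^*$-algebra generated by this action. The elements $u_{g,h}=u_g\ot(u_h^*)\op$ span a copy of $\C[G\times G]$ that is dense in $B\odot B\op$ for the norm $\|\cdot\|+\|\cdot\|_{\min}$. The representations of $B\ot_{\min}B\op$ are the \emph{tempered} representations of $G\times G$, meaning those that are weakly contained in the regular one.

We write $C^*_r(\Gamma)=C^*_r(G)$ when an isomorphism preserving the canonical traces has been fixed. The two groups then share $B$, $M$, $\cH$, $\cC$ and both norms. If $G$ has trivial amenable radical, then $C^*_r(G)$ has a unique trace, and conversely (\cite{BKKO14}). In that case every isomorphism $C^*_r(\Gamma)\cong C^*_r(G)$ preserves the traces, and $\Gamma$ has trivial amenable radical as well.

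For a finite symmetric set $E\subset G$ containing $e$, put
$$y_E=\frac1{|E|}\sum_{g\in E}u_{g,g}\;.$$
This is a self-adjoint contraction that does not have $-1$ in its spectrum, and it is the identity on $\ell^2(\Cent_G(E))$. If $E$ generates a nonamenable group, then $\|y_E\|_{\min}<1$ by Kesten's criterion.

Let $\Sigma<G$ be commensurated. Limits over $F$ are taken along the directed family of $\Sigma$-bounded sets. We call $T\in\operatorname{B}(\cH)$ \emph{$\Sigma$-tight} if
$$\lim_F\|(1-P_F)T\|=0\;.$$
The $\Sigma$-tight operators form a norm closed right ideal of $\operatorname{B}(\cH)$. It is stable under left multiplication by $\cC$, because $u_{g,h}P_F=P_{gFh^{-1}}u_{g,h}$. We say that $(G,\Sigma)$ has \emph{property (AO)} if
$$\lim_F\|z(1-P_F)\|\leq\|z\|_{\min}\quad\text{for all}\;\; z\in B\odot B\op\;.$$

The next lemma is a standard form of relative bi-exactness (cf.\ \cite[Chapter 15]{BO08}). It is the only place where the tree in Theorem \ref{thm.A} is used.

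\begin{lemma}\label{lem.tree}
Let $G$ act on a locally finite tree with amenable stabilizers and let $\Sigma$ have finite index in a vertex stabilizer. There exist a representation $\pi$ of $B\ot_{\min}B\op$ on a Hilbert space $\cH'$ and an isometry $V:\cH\to\cH'$ such that
\begin{equation}\label{eq.V}
\lim_F\|(Vz-\pi(z)V)(1-P_F)\|=0\quad\text{for all}\;\; z\in B\odot B\op\;.
\end{equation}
In particular, $(G,\Sigma)$ has property (AO).
\end{lemma}
\begin{proof}
Let $o$ be the vertex in question. Since the tree is locally finite, $\Sigma$ is commensurated, and $F$ is $\Sigma$-bounded if and only if $Fo$ is a bounded subset of the tree. The permutation representation $\rho$ of $G$ on the vertices is weakly contained in the regular representation $\lambda$. So $\pi(u_{g,h})=u_{g,h}\ot\rho(g)$ is weakly contained in $u_{g,h}\ot\lambda(g)$, which is equivalent with the regular representation of $G\times G$. Hence $\pi$ is tempered.

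Let $\eta_k$ be the normalized indicator function of the geodesic $[o,ko]$ and put $Vu_k=u_k\ot\eta_k$. Then
$$(Vu_{g,h}-\pi(u_{g,h})V)u_k=u_{gkh^{-1}}\ot(\eta_{gkh^{-1}}-\rho(g)\eta_k)\;.$$
These vectors are pairwise orthogonal. Their norms tend to $0$ as $ko$ tends to infinity, because the geodesics $[o,gkh^{-1}o]$ and $[go,gko]$ differ in a bounded number of vertices. This proves \eqref{eq.V} for $z=u_{g,h}$. The general case follows by density.
\end{proof}

\begin{lemma}\label{lem.cent}
Assume that $(G,\Sigma)$ has property (AO) and that $C^*_r(\Gamma)=C^*_r(G)$. If $C<\Gamma$ is nonamenable, then the projection onto $\ell^2(\Cent_\Gamma(C))$ is $\Sigma$-tight. In particular, $\Cent_G(C)$ is $\Sigma$-bounded for every nonamenable $C<G$.
\end{lemma}
\begin{proof}
Call this projection $Q$ and take $y=y_E$, where $E\subset C$ generates a nonamenable group. Since $Q=y^kQ$, we get $\lim_F\|(1-P_F)Q\|\leq\|y\|_{\min}^k$ for all $k$.
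\end{proof}

\subsection{Intertwining-by-bimodules}

We use the following part of Popa's theorem.

\begin{theorem}[{\cite[Theorem 2.1 and Corollary 2.3]{Po03}}]\label{thm.popa}
Let $A\subset 1_AM1_A$ and $N\subset M$ be von Neumann subalgebras. Assume that one of the following holds.
\begin{enumerate}
\item The algebra $A'\cap 1_A\langle M,e_N\rangle 1_A$ contains a nonzero positive element of finite trace.
\item There are $x_1,\dots,x_r\in M$ and $\delta>0$ with $\sum_i\|E_N(x_ia)\|_2^2\geq\delta$ for all unitaries $a\in A$.
\end{enumerate}
Then there exist projections $p\in A$ and $q\in N$, a normal unital $*$-homomorphism $\psi:pAp\to qNq$ and a nonzero partial isometry $w\in pMq$ such that $aw=w\psi(a)$ for all $a\in pAp$.
\end{theorem}

\section{Pseudogroups associated to commensurated abelian subgroups}\label{sec.pseudo}

Let $\Sigma=\Z^d$ be commensurated in $G$ and put $X=\R^d/\Z^d$. We identify $\ell^2(\Sigma)$ with $L^2(X)$, so that $u_\sigma$ becomes the character $x\mapsto\exp(2\pi i\langle x,\sigma\rangle)$. For $\Sigma'<\Sigma$, write $\Sigma'^\perp=\{x\in\R^d\mid\langle x,\Sigma'\rangle\subset\Z\}$. Define
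$$H=\{\Delta_G(g)^T\mid g\in G\}\quad\text{and}\quad\Lambda=\bigcup\Sigma'^\perp\;,$$
where $\Sigma'$ runs through the intersections of $\Sigma$ with finitely many of its conjugates. Then $\Lambda$ is an $H$-invariant subgroup of $\Q^d$ that contains $\Z^d$. It is dense in $\R^d$ when the intersection of all conjugates of $\Sigma$ is trivial.

Let $\Aff=\Lambda\rtimes H$ be the group of all maps $x\mapsto hx+q$ with $h\in H$ and $q\in\Lambda$. We denote by $\cG(\Sigma<G)$ the pseudogroup of all homeomorphisms between open subsets of $X$ that locally lift to elements of $\Aff$.

\begin{theorem}\label{thm.pseudo}
Let $C^*_r(\Gamma_1)=C^*_r(\Gamma_2)$ and let $\Sigma_i<\Gamma_i$ be commensurated subgroups isomorphic with $\Z^d$. Denote by $P_i$ the projection onto $\ell^2(\Sigma_i)$. Assume that $P_1,P_2\in\cC$, that $P_1$ is $\Sigma_2$-tight and that $P_2$ is $\Sigma_1$-tight.

Then there is a homeomorphism $f$ from a nonempty open set $U\subset\widehat\Sigma_2$ onto an open subset of $\widehat\Sigma_1$ that conjugates the restriction of $\cG(\Sigma_2<\Gamma_2)$ to $U$ onto the restriction of $\cG(\Sigma_1<\Gamma_1)$ to $f(U)$.
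\end{theorem}

The proof needs two lemmas. Compact groups are always equipped with their Haar probability measure. To a nonsingular homeomorphism $\varphi$ between open subsets of compact groups, with Jacobian $J_\varphi$, we associate the partial isometry
$$\cU_\varphi\xi=1_{\operatorname{dom}\varphi}\,J_\varphi^{1/2}\,(\xi\circ\varphi)$$
between the corresponding $L^2$-spaces. The first lemma describes the pseudogroup in terms of $\cC$, in a way that tolerates errors.

\begin{lemma}\label{lem.recog}
Let $\Sigma=\Z^d$ be commensurated in $G$. Write $P=P_\Sigma$ and $\cG=\cG(\Sigma<G)$.
\begin{enumerate}
\item Assume that $P\in\cC$. If $\varphi\in\cG$ and $x\in\operatorname{dom}\varphi$, then $\chi\,\cU_\varphi\in P\cC P$ for every $\chi\in C(X)$ that is supported in a small enough neighborhood of $x$.
\item Let $\varphi:N\to\varphi(N)$ be a nonsingular homeomorphism between open subsets of $X$. If $\|1_NT1_{\varphi(N)}-\cU_\varphi\|<1/2$ for some $T\in P\cC P$, then $\varphi\in\cG$.
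\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Sigma_g=\Sigma\cap g^{-1}\Sigma g$ and $R_g=Pu_{g,g}P$. Testing on characters gives
\begin{equation}\label{eq.R}
(R_g\xi)(x)=\frac1{[\Sigma:\Sigma_g]}\sum_{q'\in\Sigma_g^\perp/\Z^d}\xi\bigl(\Delta_G(g)^Tx+q'\bigr)\;.
\end{equation}
If $Pu_{g,h}P\neq0$, then $g\sigma_0h^{-1}=\sigma_1$ for some $\sigma_0,\sigma_1\in\Sigma$, and $Pu_{g,h}P=u_{\sigma_1}R_gu_{\sigma_0}^*$.

1. Since $P_{g\Sigma g^{-1}}=u_{g,g}Pu_{g,g}^*$, the algebra $\cC$ contains the projections onto all cosets of all the groups $\Sigma'$ in the definition of $\Lambda$. For $q\in\Sigma'^\perp$, the translation $\theta_q:\xi\mapsto\xi(\,\cdot+q)$ is a linear combination of such projections. So $\theta_q\in P\cC P$ for all $q\in\Lambda$. Also $C(X)\subset P\cC P$.

Lift $x$ to $\R^d$ and suppose that $\varphi$ is given near $x$ by $\Delta_G(g)^T(\,\cdot\,)+q$. Choose $\psi\in C(X)$ equal to $1$ near $\Delta_G(g)^Tx$ and equal to $0$ near the other points $\Delta_G(g)^Tx+q'$ in \eqref{eq.R}. Then $\chi R_g\psi\theta_q$ is a nonzero scalar multiple of $\chi\,\cU_\varphi$.

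2. We may assume that $T$ is a linear combination of operators $Pu_{g,h}P$. Let $\delta<1/2$ be the norm in the statement and fix $x\in N$. By \eqref{eq.R}, on a small connected neighborhood $N_0\subset N$ of $x$ we have
$$1_{N_0}T=\sum_{j=1}^rw_j\,\cU_{\gamma_j}\;.$$
Here the $w_j$ are continuous and the $\gamma_j\in\cG$ are distinct maps on $N_0$, each induced by a single affine map. In particular, any two of them agree only on a null set. Put $I=\{j\mid\gamma_j(x)=\varphi(x)\}$. After shrinking $N_0$, we have $\gamma_j(N_0)\subset\varphi(N)$ for $j\in I$ and $\gamma_j(N_0)\cap\varphi(N_0)=\emptyset$ for $j\notin I$. Let $Y_j$ be the set of points of $N_0$ where $\gamma_j=\varphi$.

Partition $N_0$ into countably many Borel sets $Y$, on each of which any two of the maps $\varphi,\gamma_1,\dots,\gamma_r$ either coincide or have disjoint images. Multiply $1_NT1_{\varphi(N)}-\cU_\varphi$ by $1_Y$ on the left and by $1_{\gamma_j(Y)}$ on the right. This shows that
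$$|w_j-1_{Y_j}|\leq\delta\quad\text{a.e.\ on $N_0$, for all $j\in I$.}$$
Multiplying instead by $1_{\varphi(Y)}$ on the right shows that the sets $Y_j$, $j\in I$, cover $N_0$ up to a null set.

Since $w_j$ is continuous and $N_0$ is connected, $w_j$ stays within $\delta$ of $0$ on all of $N_0$, or within $\delta$ of $1$ on all of $N_0$. So every $Y_j$, $j\in I$, is null or conull, and one of them is conull. Being closed in $N_0$, it equals $N_0$.
\end{proof}

The second lemma produces the homeomorphism. We state it for arbitrary abelian groups, because we will also use it to show that an unknown abelian group is finitely generated.

\begin{lemma}\label{lem.homeo}
Let $C^*_r(\Gamma_1)=C^*_r(\Gamma_2)$ and let $\Sigma_i<\Gamma_i$ be commensurated abelian subgroups, with duals $X_i$. Denote by $P_i$ the projection onto $\ell^2(\Sigma_i)=L^2(X_i)$. Assume that $P_1$ is $\Sigma_2$-tight and that $P_2$ is $\Sigma_1$-tight.

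For every $\delta>0$, there exist a nonempty open set $U\subset X_2$, a nonsingular homeomorphism $f$ of $U$ onto an open subset of $X_1$ and a number $\kappa>0$ such that
$$\|\kappa\,1_UP_2P_11_{f(U)}-\cU_f\|<\delta\;.$$
\end{lemma}
\begin{proof}
Let $\mu_i$ be the Haar measure on $X_i$. The conditional expectation $E_i:M\to L(\Sigma_i)$ maps $B$ onto $C^*(\Sigma_i)=C(X_i)$. So there are weak$^*$ continuous families of probability measures, $(\nu_x)_{x\in X_2}$ on $X_1$ and $(\nu^y)_{y\in X_1}$ on $X_2$, such that
$$E_2(h)(x)=\int h\,d\nu_x\quad\text{and}\quad E_1(k)(y)=\int k\,d\nu^y$$
for $h\in C(X_1)$ and $k\in C(X_2)$. These are the two disintegrations of the measure $\nu$ on $X_1\times X_2$ given by $\int h\ot k\,d\nu=\tau(hk)$. Put
$$\alpha(y,x)=\nu_x(\{y\})\quad\text{and}\quad\beta(y,x)=\nu^y(\{x\})\;.$$
Both functions are upper semicontinuous on $X_1\times X_2$.

\smallskip\noindent
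\emph{Step 1. For every $\eps>0$, there is a $c(\eps)>0$ such that for all $y\in X_1$ and all $x\in X_2$,}
\begin{equation}\label{eq.atoms}
\nu^y\{x'\mid\alpha(y,x')<c(\eps)\}\leq\eps\quad\text{and}\quad\nu_x\{y'\mid\beta(y',x)<c(\eps)\}\leq\eps\;.
\end{equation}
By symmetry, it suffices to prove the first inequality. Choose representatives $g$ for $\Sigma_2\backslash\Gamma_2$, and a finite set $F_0$ of them with $\|(1-P_{\Sigma_2F_0})P_1\|^2\leq\eps/2$. Put $c=\eps/(2|F_0|)$.

Let $Y\subset X_1$ be Borel, $p=1_Y$ and $k_g=E_2(pu_g^*)$. For a.e.\ $x$ we have $E_2(p)(x)=\nu_x(Y)$. Moreover,
$$\sum_g|k_g|^2=E_2(p)\quad\text{and}\quad|k_g|^2\leq E_2(p)\,E_2(u_gpu_g^*)\;,$$
the latter by the Cauchy-Schwarz inequality. Integrating over $O=\{x\mid\nu_x(Y)<c\}$ gives
$$\nu(Y\times O)=\int_OE_2(p)\,d\mu_2\leq\frac\eps2\,\mu_1(Y)+c\,|F_0|\,\mu_1(Y)=\eps\,\mu_1(Y)\;.$$
Apply this to the pieces of a refining sequence of finite partitions of $Y$ with mesh tending to $0$, sum over the pieces, and pass to the limit. We get
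$$\nu\{(y,x)\mid y\in Y,\;\alpha(y,x)<c\}\leq\eps\,\mu_1(Y)\;.$$
As $Y$ is arbitrary, the inequality holds for a.e.\ $y$. Since $\{\alpha<c\}$ is open, its left hand side is lower semicontinuous in $y$. So it holds for all $y$.

It follows from \eqref{eq.atoms} that $\beta>\eps$ implies $\alpha\geq c(\eps)$, and symmetrically. So $\alpha$ and $\beta$ vanish at the same points. It also follows that every $\nu_x$ has an atom.

\smallskip\noindent
\emph{Step 2. There is a continuous map $f$ from a nonempty open subset of $X_2$ to $X_1$ such that $\alpha(f(x),x)>0$ for all $x$.}

The function $x\mapsto\max_y\alpha(y,x)$ is positive and upper semicontinuous. By Baire's theorem it has a point of continuity $x_1$. Let $m$ be its value there. Cover $X_1$ by finitely many closed sets $W_j$ with $\nu_{x_1}(W_j)<3m/2$. On a small compact neighborhood $N$ of $x_1$, we have $\nu_x(W_j)<3m/2$ for all $j$ and $\max_y\alpha(y,x)\geq3m/4$. So the compact sets
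$$\{(y,x)\in W_j\times N\mid\alpha(y,x)\geq3m/4\}$$
are graphs of continuous functions of $x$, defined on finitely many closed sets that cover $N$. One of these closed sets has nonempty interior.

\smallskip\noindent
\emph{Step 3. The map $f$ is a homeomorphism between suitable open sets.}

The functions $a(x)=\alpha(f(x),x)$ and $b(x)=\beta(f(x),x)$ are positive and upper semicontinuous. Let $x_0$ be a point of continuity of both and put $y_0=f(x_0)$.

Given $\eta>0$, choose closed neighborhoods $W$ of $y_0$ and $N'$ of $x_0$ with $\nu_{x_0}(W)<a(x_0)+\eta$ and $\nu^{y_0}(N')<b(x_0)+\eta$. By weak$^*$ continuity of the measures and continuity of $a,b$ at $x_0$, every small enough neighborhood $N$ of $x_0$ satisfies $f(N)\subset W$ and
\begin{equation}\label{eq.isol}
\nu_x\bigl(W\setminus\{f(x)\}\bigr)<\eta\;,\qquad\nu^{f(x)}\bigl(N\setminus\{x\}\bigr)<\eta\qquad\text{for all}\;\;x\in N\;.
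\end{equation}
Take $\eta=b(x_0)/2$ and $N$ so small that $b>\eta$ on $N$. The second inequality shows that $f$ is injective on $N$.

Next take $\eta=c(b(x_0)/2)$. For $y\in W$ close to $y_0$, we have $\nu^y(N)>b(x_0)/2$. By \eqref{eq.atoms}, there is then an $x\in N$ with $\alpha(y,x)\geq\eta$, and \eqref{eq.isol} forces $y=f(x)$. So $f(N)$ is a neighborhood of $y_0$ for every neighborhood $N$ of $x_0$. Being also injective on a compact neighborhood of $x_0$, the map $f$ restricts to a homeomorphism between open neighborhoods of $x_0$ and $y_0$.

\smallskip\noindent
\emph{Step 4. The norm estimate.}

We have $\langle P_2\xi,\zeta\rangle=\int\xi(y)\overline{\zeta(x)}\,d\nu(y,x)$ for $\xi\in L^2(X_1)$ and $\zeta\in L^2(X_2)$. Let $\eta>0$ and let $U$ be a small open neighborhood of $x_0$. Split the restriction of $\nu$ to $f(U)\times U$ into its parts on and off the graph of $f$.

By \eqref{eq.isol}, the marginals of the part off the graph are at most $\eta\mu_1$ and $\eta\mu_2$. So it defines an operator of norm at most $\eta$. The part on the graph has marginals $(b\circ f^{-1})\mu_1$ and $a\mu_2$. Hence $f$ is nonsingular with $J_f=a/b$, and this part defines the operator $\xi\mapsto a\,(\xi\circ f)=\sqrt{ab}\;\cU_f\xi$. The lemma follows with $\kappa=(a(x_0)b(x_0))^{-1/2}$, by taking $\eta$ and $U$ small enough.
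\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pseudo}]
Apply Lemma \ref{lem.homeo} with $\delta=1/5$ and put $R=\kappa P_2P_1\in\cC$. Let $\varphi\in\cG(\Sigma_1<\Gamma_1)$ have its domain and range in $f(U)$, and let $y\in\operatorname{dom}\varphi$. By Lemma \ref{lem.recog}.1, we find a contraction $T=\chi\,\cU_\varphi\in P_1\cC P_1$ with $\chi=1$ on an open neighborhood $N$ of $y$. Then $RTR^*\in P_2\cC P_2$. Since $T=1_{f(U)}T1_{f(U)}$, we have
$$\|1_URTR^*1_U-\cU_fT\cU_f^*\|\leq2\delta+\delta^2<1/2\;.$$
Let $\psi$ be the restriction of $f^{-1}\varphi f$ to $N'=f^{-1}(N)$. Then $1_{N'}\cU_fT\cU_f^*1_{\psi(N')}=\cU_\psi$. By Lemma \ref{lem.recog}.2, we get $\psi\in\cG(\Sigma_2<\Gamma_2)$. As $y$ was arbitrary, $f^{-1}\varphi f\in\cG(\Sigma_2<\Gamma_2)$. The reverse inclusion follows in the same way, using $R^*$.
\end{proof}

We next extract linear algebra from a topological conjugacy. Write $H_i$, $\Lambda_i$ and $\Aff_i$ for the groups associated with $\Sigma_i<\Gamma_i$.

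\begin{proposition}\label{prop.linear}
Assume that the conclusion of Theorem \ref{thm.pseudo} holds and that $\Lambda_1,\Lambda_2$ are dense in $\R^d$. Then $H_1$ and $H_2$ are conjugate in $\GL_d(\Q)$. If moreover $H_1$ is discrete in $\GL_d(\R)$, there is a $D\in\GL_d(\R)$ with $DH_2D^{-1}=H_1$ and $D\Lambda_2=\Lambda_1$.
\end{proposition}
\begin{proof}
Shrinking $U$, we view $f$ as a homeomorphism between open subsets of $\R^d$. Let $U_0$ be a ball with closure in $U$. For small $q\in\Lambda_2$, the map $f(x)\mapsto f(x+q)$ on the connected set $f(U_0)$ is locally given by elements of $\Aff_1$. It is therefore given by a single $\gamma_q\in\Aff_1$. By density of $\Lambda_2$, we obtain for all small $t\in\R^d$ an affine map $\gamma_t$ with
$$f(x+t)=\gamma_t(f(x))\quad\text{for all}\;\;x\in U_0\;.$$
The map $t\mapsto\gamma_t$ is a continuous local homomorphism into the affine group of $\R^d$, hence smooth. So $f$ is smooth, and by symmetry it is a diffeomorphism. The linear parts $\ell_t$ of the $\gamma_t$ generate an abelian group $L$, and $df(x+t)=\ell_t\,df(x)$.

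Take $x\in\Lambda_2\cap U_0$ and put $D=df(x)$. For $h\in H_2$, the map $\gamma(v)=x+h(v-x)$ belongs to $\Aff_2$ and fixes $x$. So $f\gamma=\gamma'f$ near $x$ for some $\gamma'\in\Aff_1$, whose linear part is $DhD^{-1}$. From $\gamma(v+t)=\gamma(v)+ht$, we get $\gamma'\gamma_t\gamma'^{-1}=\gamma_{ht}$ for small $t$. Thus $H:=DH_2D^{-1}$ is contained in $H_1$ and normalizes $L$.

Apply the same argument to $f^{-1}$ at a point $f(x+t)\in\Lambda_1$ with $t$ small. With $\ell=\ell_t$, we find
$$H\subset H_1\subset\ell H\ell^{-1}\;.$$
For $h\in H$, the element $\ell h\ell^{-1}h^{-1}$ lies in $L\cap\ell H\ell^{-1}$. Since $L$ is abelian, this group equals $L\cap H$. So $\ell h\ell^{-1}\in H$, and we conclude that $H_1=DH_2D^{-1}$.

The equations $D'h=(DhD^{-1})D'$, $h\in H_2$, are linear in $D'$ with rational coefficients. They have an invertible real solution, and hence an invertible rational one.

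Finally, assume that $H_1$ is discrete. Then $\ell_q=1$ for all small $q\in\Lambda_2$, so $f$ is affine near $x$ and $\gamma_q$ is the translation by $Dq$. Hence $Dq\in\Lambda_1$. A dense subgroup of $\R^d$ is generated by its small elements, so $D\Lambda_2\subset\Lambda_1$. The reverse inclusion follows by symmetry.
\end{proof}

We end this section by showing that the hypothesis $P_i\in\cC$ can be arranged.

\begin{lemma}\label{lem.jones}
Let $G$ have trivial amenable radical and let $\Sigma\cong\Z^d$, $d\geq1$, be a commensurated subgroup such that $(G,\Sigma)$ has property (AO). There is a subgroup $\Sigma'\cong\Z^d$, commensurate with $\Sigma$, such that $P_{\Sigma'}\in\cC$.
\end{lemma}
\begin{proof}
By Section \ref{subsec.comm}, we may assume that $\Sigma$ is centralized by a nonamenable group $C$, generated by a finite symmetric set $E\ni e$. Put $y=y_E$ and choose a $\Sigma$-bounded set $F$ with $r:=\|y(1-P_F)\|<1$.

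The group $C$ acts on $G/\Sigma$ by conjugation. Let $\Omega\subset G$ be the union of the cosets in one orbit. Then $\ell^2(\Omega)$ is $y$-invariant, and $\|yP_\Omega\|\leq r$ for all but the finitely many $\Omega$ that meet $F$.

We claim that $\|yP_\Omega\|<1$ whenever $\Omega/\Sigma$ is infinite. Otherwise there are almost $C$-invariant unit vectors $\xi_n\in\ell^2(\Omega)$, and they satisfy $\liminf_n\|P_F\xi_n\|\geq1-r$. A pointwise limit point of the probability measures $g\Sigma\mapsto\|P_{g\Sigma}\xi_n\|^2$ is then a nonzero finite invariant measure on an infinite transitive $C$-set. This is absurd.

Let $K$ be the union of those $\Omega$ that meet $F$ and consist of finitely many cosets. Then $K$ is $\Sigma$-bounded and $\|y(1-P_K)\|<1$. Let $C_0$ be the kernel of the action of $C$ on the finite set $K/\Sigma$. For $g\in K$, the map $c\mapsto g^{-1}cgc^{-1}$ is a homomorphism $C_0\to\Sigma$. So $C_1=[C_0,C_0]$ centralizes $K$.

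Since $C/C_1$ is amenable, a $C_1$-invariant mean on $G\setminus K$ would give a $C$-invariant one, contradicting $\|y(1-P_K)\|<1$. So there is a finite symmetric set $E_1\subset C_1$, containing $e$, with $\|y_{E_1}(1-P_K)\|<1$. It follows that $P_K=\lim_ny_{E_1}^n\in\cC$, and that $K=\Cent_G(E_1)$ is a group containing $\Sigma$ with finite index.

It remains to pass to a free abelian subgroup. Let $\Sigma_0<\Sigma$ be a finite index subgroup that is normal in $K$, and put $K_0=\Cent_K(\Sigma_0)$. The center of $K_0$ has finite index. By Schur's theorem, the torsion elements of $K_0$ form a finite normal subgroup with quotient $\Z^d$. The intersection of all conjugates of $K$ is amenable and normal, hence trivial. So we can choose a decreasing sequence of finite intersections $K_n$ of conjugates of $K$, each normal in $K$, with $\bigcap_nK_n=\{e\}$. Note that $P_{K_n}\in\cC$.

Suppose that a coset $gK_0\subset K$ meets all $K_n$. For $\sigma\in\Sigma_0$, the commutator $g\sigma g^{-1}\sigma^{-1}$ depends only on this coset. So it lies in every $K_n$ and is trivial, which means that $g\in K_0$. Hence for large $n$, the group $K_n$ is contained in $K_0$ and is torsion-free. Take $\Sigma'=K_n$.
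\end{proof}

\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

In this section, $G$ is as in Theorem \ref{thm.A} and $C^*_r(\Gamma)=C^*_r(G)$. We fix a finite index subgroup $\Sigma\cong\Z^d$ of a vertex stabilizer in $G$ whose centralizer is nonamenable. We keep the notation $u_g$, $u_{g,h}$, $P_F$ for $G$, and write $v_s$, $v_{s,t}$, $Q_S$ for the corresponding objects for $\Gamma$. The letter $F$ always denotes a $\Sigma$-bounded subset of $G$.

\begin{proposition}\label{prop.subgroup}
There is a commensurated abelian subgroup $Z<\Gamma$ such that an operator on $\cH$ is $Z$-tight if and only if it is $\Sigma$-tight. Moreover, $(\Gamma,Z)$ has property (AO).
\end{proposition}
\begin{proof}
Call a set $S\subset\Gamma$ \emph{small} if $Q_S$ is $\Sigma$-tight. Small sets are stable under subsets, finite unions, and left and right translations. By Lemmas \ref{lem.tree} and \ref{lem.cent}, the centralizer of any nonamenable subgroup of $\Gamma$ is small. Put
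$$S_F=\{s\in\Gamma\mid\|P_Fv_s\|_2^2\geq1/2\}\;.$$
Fix $y=y_E$, where $E\subset\Cent_G(\Sigma)$ generates a nonamenable group. Thus $yP_\Sigma=P_\Sigma$ and $\|y\|_{\min}<1$.

\smallskip\noindent
\emph{Step 1. Each $S_F$ is covered by finitely many sets of the form $s\Cent_\Gamma(C)$ with $C<\Gamma$ nonamenable. In particular, $S_F$ is small.}

By compactness, it suffices to show that every ultrafilter $\omega$ on $S_F$ contains a subset of such a coset. Define the state $\phi(T)=\lim_{s\to\omega}\langle Tv_s,v_s\rangle$ on $\operatorname{B}(\cH)$. The function $(a,b)\mapsto\phi(v_{a,b})$ is the indicator function of the subgroup
$$L=\{(a,b)\in\Gamma\times\Gamma\mid asb^{-1}=s\;\text{ for $\omega$-almost all }s\}\;.$$
Suppose that $L$ is amenable. Then $|\phi(z)|\leq\|z\|_{\min}$ on $\C[\Gamma\times\Gamma]$, and hence on $B\odot B\op$. Since $P_{g\Sigma}\leq u_{g,e}\,y^{2k}u_{g,e}^*$ for all $k$, we get $\phi(P_{g\Sigma})=0$ for all $g\in G$. This contradicts $\phi(P_F)\geq1/2$.

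So $L$ has a finitely generated nonamenable subgroup $L_0$. The set of all $s\in S_F$ that are fixed by $L_0$ belongs to $\omega$. Pick $s_0$ in it. The second coordinate maps $L_0$ isomorphically onto a subgroup $C<\Gamma$, and $s_0^{-1}s$ commutes with $C$ for all $s$ in this set.

\smallskip\noindent
\emph{Step 2. We have $\lim_F\|(1-Q_{S_F})P_\Sigma\|=0$.}

Fix $\eps>0$. Approximating a high power of $y$, we find $z=\sum z_{a,b}v_{a,b}\in\C[\Gamma\times\Gamma]$ with $\|zP_\Sigma-P_\Sigma\|<\eps$ and $\|z\|_{\min}<\eps$. Define the isometry $W:\cH\to\cH\ot\cH$ by $Wv_s=v_s\ot v_s$, and put $\tilde z=\sum z_{a,b}\,v_{a,b}\ot v_{a,b}$. Then $Wz=\tilde zW$.

Take $V$ and $\pi$ from Lemma \ref{lem.tree}. The representation $(a,b)\mapsto\pi(v_{a,b})$ of $\Gamma\times\Gamma$ is tempered. By Fell's absorption principle, the operator
$$z'=\sum\overline{z_{a,b}}\;v_{a,b}^*\ot\pi(v_{a,b}^*)$$
has norm at most $\|z\|_{\min}$. By \eqref{eq.V}, the norm of $\bigl((1\ot V)\tilde z^*-z'(1\ot V)\bigr)(1\ot(1-P_F))$ tends to $0$. So for large $F$, we have $\|(1\ot(1-P_F))\tilde z\|<\eps$, and therefore
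$$\|(1\ot(1-P_F))WP_\Sigma\|<2\eps\;.$$
For $\xi=\sum_s\xi_sv_s\in\cH$, we have
$$\|(1\ot(1-P_F))W\xi\|^2=\sum_s|\xi_s|^2\,\|(1-P_F)v_s\|_2^2\geq\tfrac12\,\|(1-Q_{S_F})\xi\|^2\;.$$
Hence $\|(1-Q_{S_F})P_\Sigma\|\leq2\sqrt2\,\eps$, which proves Step 2.

Let $\cT$ be the set of operators $T$ for which the infimum of $\|(1-Q_S)T\|$ over all small $S$ is zero. This is a closed right ideal that is stable under left multiplication by $\cC$. By Steps 1 and 2, it contains $P_\Sigma$, and hence every $P_F$. Conversely, every $Q_S$ with $S$ small is $\Sigma$-tight. So \emph{$\cT$ is exactly the set of $\Sigma$-tight operators}.

\smallskip\noindent
\emph{Step 3. There is a commensurated subgroup $Z<\Gamma$ such that the small sets are exactly the $Z$-bounded sets.}

By Steps 1 and 2, there are small subgroups $Z_1,\dots,Z_r<\Gamma$ and elements $s_i\in\Gamma$ such that $\sum_i\|Q_{s_iZ_i}u_\sigma\|_2^2\geq1/2$ for all $\sigma\in\Sigma$. Average the operators $u_\sigma^*Q_{s_iZ_i}u_\sigma$ over $\sigma$ with respect to an invariant mean on $\Sigma$. For some $i$, the result is a nonzero positive element of $L(\Sigma)'\cap\langle M,e_{L(Z_i)}\rangle$ of trace at most $1$. Put $Z=Z_i$. By Theorem \ref{thm.popa}, there are a $*$-homomorphism $\psi:L(\Sigma)\to L(Z)$, possibly nonunital, and a nonzero partial isometry $w\in M$ with $aw=w\psi(a)$ for all $a\in L(\Sigma)$.

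Suppose that a small set $S$ contains elements $t_1,t_2,\dots$ from distinct right cosets $Zt_n$. Then $\|E_{L(Z)}(v_{t_n}x)\|_2\to0$ for every $x\in M$. Fix $g\in G$ and put $a_n=E_{L(\Sigma)}(wv_{t_n}u_g^*)$. As $\|a_n\|\leq1$, we get
$$\|a_n\|_2^2=\tau(a_n^*wv_{t_n}u_g^*)=\tau\bigl(\psi(a_n^*)\,E_{L(Z)}(v_{t_n}u_g^*w)\bigr)\to0\;.$$
So $\|P_F(wv_{t_n})\|_2\to0$ for every $F$. On the other hand, take $x\in B$ with $\|x-w\|_2\leq\|w\|_2/4$. Since $xQ_S$ is $\Sigma$-tight, there is an $F$ such that $\|(1-P_F)(wv_s)\|_2\leq\|w\|_2/2$ for all $s\in S$. This is a contradiction, because $\|wv_s\|_2=\|w\|_2$.

Thus every small set lies in finitely many right cosets of $Z$. Applying this to the small sets $sZ$ shows that $Z$ is commensurated. This proves Step 3, and with it the equality of the two notions of tightness.

\smallskip\noindent
\emph{Step 4. The group $Z$ is virtually abelian.}

Choose $F$ with $\|(1-P_F)Q_Z\|\leq1/2$ and let $c\in L(Z)$ be a nonzero central projection. Every unitary $a\in L(Z)c$ satisfies $\|P_Fa\|_2^2\geq\frac34\|c\|_2^2$. By Theorem \ref{thm.popa}, a corner of $L(Z)c$ has a nonzero normal $*$-homomorphism into the abelian algebra $L(\Sigma)$. So $c$ dominates a nonzero abelian projection. Hence $L(Z)$ is of type I, and $Z$ is virtually abelian by \cite{Ka69}.

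We replace $Z$ by an abelian subgroup of finite index. Property (AO) passes from $(G,\Sigma)$ to $(\Gamma,Z)$, because every $P_F$ is $Z$-tight and
$$\|z(1-Q_S)\|\leq\|z(1-P_F)\|+\|z\|\,\|P_F(1-Q_S)\|\;.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
By Section \ref{subsec.two}, the isomorphism preserves the traces and $\Gamma$ has trivial amenable radical. Take $Z<\Gamma$ as in Proposition \ref{prop.subgroup}. By Lemma \ref{lem.homeo}, the compact abelian group $\widehat Z$ has an open subset that is homeomorphic with a nonempty open subset of $\R^d$. A locally Euclidean compact group is a Lie group, so $Z$ is finitely generated of rank $d$. Passing to a finite index subgroup, we may assume that $Z\cong\Z^d$.

By Lemma \ref{lem.jones}, we may replace $Z$ and $\Sigma$ by commensurate copies of $\Z^d$ such that $Q_Z$ and $P_\Sigma$ belong to $\cC$. This does not affect tightness. Theorem \ref{thm.pseudo} and Proposition \ref{prop.linear} now show that $\Delta_\Gamma(\Gamma)$ and $\Delta_G(G)$ are conjugate in $\GL_d(\Q)$.

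Finally, let $\Gamma$ act on a locally finite tree with a vertex stabilizer $Z'$ that is virtually $\Z^{d'}$. Both $(\Gamma,Z)$ and $(\Gamma,Z')$ have property (AO). Both $Z$ and $Z'$ have a finite index subgroup with nonamenable centralizer. By Lemma \ref{lem.cent}, each is virtually contained in the other.
\end{proof}

\section{Proofs of Theorems \ref{thm.B} and \ref{thm.C}}

We use Pimsner's exact sequence (\cite{Pi86}) in the following form. If $G$ is a multiple HNN extension of $\Sigma$ along embeddings $\iota_e,\theta_e:\Sigma_e\to\Sigma$, then
$$\cdots\to\bigoplus_eK_j(C^*_r(\Sigma_e))\xrightarrow{\;\sum_e(\iota_{e*}-\theta_{e*})\;}K_j(C^*_r(\Sigma))\to K_j(C^*_r(G))\to\bigoplus_eK_{j-1}(C^*_r(\Sigma_e))\to\cdots$$
is exact.

\begin{proof}[Proof of Theorem \ref{thm.B}]
Assume that the C$^*$-algebras are isomorphic. Both have a unique trace, so we may assume that $2\leq n'<|m'|$. By Theorem \ref{thm.A}, the numbers $m/n$ and $m'/n'$ generate the same subgroup of $\Q^\times$. Both have absolute value larger than $1$, so $m/n=m'/n'$.

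The exact sequence gives $K_1(C^*_r(\BS(n,m)))\cong\Z\oplus\Z/(m-n)\Z$. Hence $|m-n|=|m'-n'|$. Dividing by $|m/n-1|$, we find $n=n'$, and then $m=m'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Put $\Sigma=\Z^2$ and $T_k=\left(\begin{smallmatrix}2&k\\0&2\end{smallmatrix}\right)$. Define
$$G_k=\langle\Sigma,t,c_1,c_2\mid t\sigma t^{-1}=T_k\sigma\;,\;\;c_i\sigma c_i^{-1}=\sigma\;\;\text{for}\;\;\sigma\in\Sigma,\;i=1,2\rangle\;.$$
We show that the groups $G_k$ with $k$ odd and positive have the required properties. They are finitely presented and torsion-free. Note that $G_k=N_k*_\Sigma(\Sigma\times\F_2)$, where $N_k=\langle\Sigma,t\rangle$ and $\F_2=\langle c_1,c_2\rangle$.

\smallskip\noindent
\emph{C$^*$-simplicity.} The group $G_k$ acts transitively on the vertices $G_k/\Sigma$ of its locally finite Bass-Serre tree, and $c_1,c_2$ are hyperbolic without common fixed end. So the action on the boundary is minimal and strongly proximal. Every half-tree contains a ray $(gt^j\Sigma)_{j\geq0}$, whose pointwise stabilizer $g\bigl(\bigcap_jT_k^j\Sigma\bigr)g^{-1}$ is trivial. The boundary action is therefore topologically free. By \cite{KK14}, $G_k$ is C$^*$-simple. In particular, its amenable radical is trivial.

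\smallskip\noindent
\emph{The von Neumann algebras.} Put $A=L(\Sigma)=L^\infty(\R^2/\Z^2)$. Conjugation by $u_t$ acts on $A$ by composition with $T_k^T(x,y)=(2x,2y+kx)$. Denoting the fractional part by $\{\cdot\}$, define
$$\varphi(x)=-\sum_{j\geq0}2^{-j-1}\{2^jx\}\quad\text{and}\quad\Phi_k(x,y)=(x,y+k\varphi(x))\;.$$
Then $\varphi(2x)=2\varphi(x)+\{x\}$. So $\Phi_k$ is an invertible measure preserving transformation with $\Phi_k\circ T_0^T=T_k^T\circ\Phi_k$.

The algebra $L(N_k)$ is the crossed product by $\Z$ of the natural extension of $T_k^T$. Hence $\Phi_k$ induces a trace preserving isomorphism $L(N_k)\to L(N_0)$ that restricts to an automorphism of $A$. This automorphism extends to $A\mathbin{\overline\ot}L(\F_2)$. Taking amalgamated free products over $A$, we get $L(G_k)\cong L(G_0)$.

\smallskip\noindent
\emph{K-theory.} The K-theory of $C^*(\Sigma)$ is the exterior algebra of $\Z^2$. The letters $c_i$ contribute the zero map to the exact sequence. The letter $t$ contributes $0$ in degree $0$, the invertible map $1-T_k$ in degree $1$, and $1-\det T_k=-3$ in degree $2$. So
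$$K_0(C^*_r(G_k))\cong\Z^5\oplus\Z/3\Z\quad\text{and}\quad K_1(C^*_r(G_k))\cong\Z^5\;.$$
The group $G_k$ is torsion-free and satisfies the Baum-Connes conjecture (\cite{Oy01}), so that $\tau_*(K_0)=\Z$. Thus $K_0=\Z[1]\oplus\ker\tau_*$, with $\ker\tau_*\cong\Z^4\oplus\Z/3\Z$ for every $k$.

\smallskip\noindent
\emph{Nonisomorphism.} A nontrivial element of $\F_2$ fixes a unique vertex in the tree of the amalgam $N_k*_\Sigma(\Sigma\times\F_2)$, so its centralizer lies in $\Sigma\times\F_2$. Hence the conjugation action of $\F_2$ on $G_k\setminus\Sigma$ has cyclic stabilizers. With $E=\{e,c_1^{\pm1},c_2^{\pm1}\}$, it follows that $P_\Sigma=\lim_ny_E^n\in\cC$.

Every conjugate of $\Sigma$ contains some $T_k^j\Sigma=t^j\Sigma t^{-j}$, and $4^j\Sigma\subset T_k^j\Sigma\subset2^{j-1}\Sigma$ for $j\geq1$. So $\Lambda=\Z[1/2]^2$, and $H$ is the discrete group generated by $T_k^T$.

Assume that $C^*_r(G_k)\cong C^*_r(G_l)$. By Lemmas \ref{lem.tree} and \ref{lem.cent}, the two copies of $\Sigma$ satisfy the hypotheses of Theorem \ref{thm.pseudo}. Proposition \ref{prop.linear} provides a linear map $D$ with $D\Lambda=\Lambda$ and $DT_k^TD^{-1}=(T_l^T)^{\pm1}$. Comparing eigenvalues shows that the sign is $+$. For odd $k$, we have
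$$\Lambda/(T_k^T-2)\Lambda\cong\Z[1/2]\oplus\Z/k\Z\;.$$
So if $k$ and $l$ are odd and positive, then $k=l$.
\end{proof}

\begin{remark}\label{rem.final}
The doubling map of $\T^2$ and the maps $z\mapsto z^{\pm4}$ of $\T$ are all measurably conjugate to the one-sided uniform Bernoulli shift on four symbols. By the argument above, the two rank one groups
$$\langle a,t,c_1,c_2\mid tat^{-1}=a^{\pm4},\;c_iac_i^{-1}=a\rangle$$
have the same II$_1$ factor as the rank two groups $G_k$. So $L(G)$ determines neither $d$ nor the signs in $\Delta_G(G)$.

Also, let $h_1,\dots,h_r\in\GL_d(\Q)$. Adjoin to $\Z^d$ stable letters acting as $2,1,1$, and further stable letters acting as $h_1,\dots,h_r$ on finite index subgroups. The resulting group is C$^*$-simple by the same argument as for $G_k$, and its modular image is $\langle2,h_1,\dots,h_r\rangle$.
\end{remark}

\end{document}
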